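# Tensor tomography and lens rigidity for non-trapping and Lorentzian metrics

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider the geodesic X-ray transform and the lens rigidity problem on compact non-trapping manifolds with strictly convex boundary, in dimension at least three. Conjugate points are allowed, and no convex foliation is assumed. We prove that the transform is s-injective on tensors of every order unless the metric focuses in a very degenerate way, and that an open dense set of smooth metrics has no such focusing. Under the same condition, a Gevrey metric is determined by its lens data among smooth metrics, with no closeness assumption. The method does not use ellipticity. It also shows that a simple Lorentzian metric of Gevrey class is determined by the time separation between two Cauchy surfaces, and it gives uniqueness for simple Riemannian metrics with sources on an arbitrarily small part of the boundary.

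## 1 Introduction

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n$ with boundary. Its *lens data* assign to each inward unit vector at $\partial M$ the exit vector and the length of the geodesic it generates. Vectors at $\partial M$ are identified by their tangential projections. The lens rigidity problem asks whether these data determine $g$ up to a diffeomorphism fixing $\partial M$. For simple metrics it is equivalent to Michel's boundary rigidity problem [Mi] for the distance function $\rho_g$. Rays in real media form caustics, however, so one would like to work in the following larger class.

**Definition 1** *A smooth metric $g$ on $M$ is* non-trapping *if $\partial M$ is strictly convex and all maximal geodesics have finite length. It is* simple *if, in addition, there are no conjugate points.*

Simple surfaces are boundary rigid [PU], and so are metrics close to flat ones [BI]. Stefanov and Uhlmann [SU1] proved local rigidity near generic simple metrics. They later allowed conjugate points, provided that every covector is conormal to a geodesic without them [SU2], [SU3]. Stefanov, Uhlmann and Vasy [SUV2] proved lens rigidity for $n\ge3$ when $M$ has a strictly convex foliation. Even simple metrics may have no such foliation [A], [L]. When both metrics are real analytic, see [V], [GGJ].

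The linearized problem concerns the geodesic X-ray transform
$$I_gf(\gamma)=\int f_{i_1\dots i_m}(\gamma(t))\,\dot\gamma^{i_1}(t)\cdots\dot\gamma^{i_m}(t)\,dt$$
of symmetric tensors of order $m=2$. We treat all orders $m\geq0$.

**Definition 2** *$I_g$ is* s-injective *if every smooth $f$ with $I_gf=0$ is the symmetric differential $dp$ of a smooth tensor $p$ vanishing on $\partial M$. For $m=0$ this means $f=0$.*

Whether this holds for all non-trapping metrics is a well-known open question [PSU]. For $n\ge3$ and $m\le2$ it holds in the presence of a convex foliation [UV], [SUV1], and generically in the settings of [SU1], [SU2]. The effect of conjugate points on singularities is analyzed in [SU4], [MSU], [HU]. We will exclude only one kind of conjugacy.

For a unit vector $v$ at $x$ and $0\ne\xi\perp v$, let $J_{v,\xi}$ be the Jacobi field with $J(0)=0$, $J'(0)=\xi$ along the maximal geodesic through $(x,v)$.

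**Definition 3** *The metric $g$ has* rigid focusing *if there are $x\in M$ and $0\neq\xi\in T_xM$ such that $J_{v,\xi}$ has a second zero for all $v$ in a non-empty open subset of the unit sphere of $\xi^\perp$.*

Thus one and the same $\xi$ must be a conjugate direction for a full $(n-2)$-parameter family of geodesics.

**Theorem 1** *Let $g$ be a smooth non-trapping metric without rigid focusing, $n\ge3$. Then $I_g$ is s-injective on tensors of every order.*

**Theorem 2** *Let $n\ge3$. The metrics without rigid focusing contain an open dense subset of the non-trapping metrics on $M$, in the $C^\infty$ topology. In particular, $I_g$ is s-injective for generic non-trapping metrics.*

For the non-linear problem we need more regularity from one of the two metrics.

**Definition 4** *A metric is* Gevrey *if each interior point has a smooth chart in which $|\partial^\alpha g_{ij}|\le C^{|\alpha|+1}(\alpha!)^s$ for some $C$, some $s<\infty$ and all $\alpha$.*

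This class contains the analytic metrics. It also admits cutoff functions, so analytic continuation is not available in it.

**Theorem 3** *Let $g$ be a Gevrey non-trapping metric without rigid focusing, $n\ge3$. Let $\hat g$ be a smooth metric on $M$ with strictly convex boundary, the same induced boundary metric and the same lens data. Then $g=\psi^*\hat g$ for a diffeomorphism $\psi$ fixing $\partial M$.*

The proofs do not require the conormals of the available geodesics to cover $T^*M$. They therefore apply to timelike geodesics.

Consider a connected globally hyperbolic spacetime, and let $\Omega$ be the region between two disjoint, non-compact, smooth spacelike Cauchy surfaces $S_-$ and $S_+$. Call the metric *simple in $\Omega$* if timelike geodesics in $\Omega$ have no conjugate points, and at most one of them joins a given point of $S_-$ to a given point of $S_+$. Here $\rho_g$ denotes the time separation function.

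**Theorem 4** *Let $g$ be a smooth Lorentzian metric, simple in $\Omega$.*

*(a) If a smooth symmetric tensor $f$, compactly supported in the interior of $\Omega$, integrates to zero over all timelike geodesics, then $f=dp$ with $p=0$ near $S_\pm$.*

*(b) Let $g$ be Gevrey. Let $\hat g$ be a smooth metric, simple in $\Omega$, and equal to $g$ outside a compact subset of the interior of $\Omega$. If $\rho_g=\rho_{\hat g}$ on $S_-\times S_+$, then $g=\psi^*\hat g$ for a diffeomorphism $\psi$ of $\Omega$ equal to the identity near $S_\pm$.*

Earlier results on this problem concern surfaces [ADH], pairs of analytic metrics [LOY] and stationary metrics [UYZ]. There is a Riemannian counterpart with incomplete data.

**Theorem 5** *Let $g$ be a smooth simple Riemannian metric, and let $O\subset\partial M$ be open and non-empty.*

*(a) If a smooth symmetric tensor $f$, supported in the interior, integrates to zero over all geodesics issued from $O$, then $f=dp$ with $p=0$ near $\partial M$.*

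*(b) Let $g$ be Gevrey, and let $\hat g$ be smooth, simple and equal to $g$ near $\partial M$. If $\rho_g=\rho_{\hat g}$ on $O\times\partial M$, then $g=\psi^*\hat g$ for a diffeomorphism $\psi$ fixing $\partial M$.*

These uniqueness results rest on a local theorem which needs convexity in one direction only. Let $g$ be a smooth metric of any signature, $n\ge 2$, with geodesic vector field $X$. Let $v_0$ be a vector at $x_0$ with $g(v_0,v_0)=\pm1$. Unit vectors are always understood to have this same sign. Let $F$ be a smooth function with
$$F(x_0)=0,\quad dF(x_0)\ne0,\quad dF(v_0)=0,\quad \operatorname{Hess}F(v_0,v_0)<0.\tag{1.1}$$

**Theorem 6** *(a) Let $u(x,v)$ be smooth near $(x_0,v_0)$ and homogeneous of degree $m-1$ in $v$, and let $Xu$ be a polynomial in $v$. If $\partial_v^mu=0$ for $F(x)<0$, then $\partial_v^mu=0$ near $(x_0,v_0)$.*

*(b) Let $\Phi$ be a local diffeomorphism, defined near $(x_0,v_0)$, between the unit tangent bundles of $g$ and of a smooth metric $\hat g$, which intertwines the geodesic flows. Let $y(x,v)$ be the base point of $\Phi(x,v)$, extended with degree $0$ in $v$. Assume that one of the metrics is Gevrey. If $\partial_vy=0$ for $F(x)<0$, then $\partial_vy=0$ near $(x_0,v_0)$.*

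Since $\Phi=(y,Xy)$, the conclusion of (b) says that $\Phi$ is the differential of a local isometry.

The proof of Theorem 6 has two steps. First, a weighted identity of Pestov type (cf. [PS], [PaS]) gives analytic bounds in $v$, although the coefficients are only smooth in $x$. Then we regard the Taylor coefficients in $v$ as one vector on which a shift operator acts, as in [ABK]. Its Borel transform solves an equation of Schrödinger type, to which we apply a convexity argument in the spirit of [EKPV]. This replaces the moment argument in Helgason's support theorem [He]. The polynomial dependence on $v$ is essential, in view of Boman's example [Bo].

The global results follow by deforming geodesics, as was done in the analytic category in [BQ], [KS]. The deformation can stop at a geodesic with conjugate points, and we show that this forces rigid focusing.

Two natural goals are not reached here. We do not know whether rigid focusing can be allowed in Theorems 1 and 3. It is a real obstruction to the deformation argument, as odd functions near a long arc of a great circle on the round sphere show. We also do not remove the Gevrey hypothesis, so Michel's conjecture for two arbitrary smooth metrics is not settled.

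Section 2 fixes the local setting. The two estimates are proved in sections 3 and 4, and Theorem 6 in section 5. Section 6 contains the proofs of Theorems 1, 3, 4 and 5, and section 7 that of Theorem 2.

## 2 Preliminaries

We put the situation of Theorem 6 in a normal form.

In case (b), set $\psi(x)=y(x,v_0)$ in some chart. For $F(x)\le0$ we have $\Phi=d\psi$, so $\psi^*\hat g=g$ there. Hence $\psi$ is a local diffeomorphism, and we use it to identify the two manifolds. Now $g=\hat g$ and $\Phi=\mathrm{Id}$ over $\{F\le0\}$. The hypothesis and the conclusion have become symmetric in $g$ and $\hat g$, so we may assume that $\hat g$ is Gevrey. In a Gevrey chart, with Christoffel symbols $\Gamma$ and $\hat\Gamma$,
$$X^2y+\hat\Gamma(y)(Xy,Xy)=0,\qquad y=x\ \text{ for }F(x)\le0.\tag{2.1}$$

In both cases, a polynomial change of coordinates gives $x_0=0$, $v_0=e_1$, $\Gamma(0)=0$ and $dF(0)\in\mathbf R_+dx^n$. Write $x=(x^1,x'',x^n)$, and rescale by
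$$x\mapsto(rx^1,r^{3/2}x'',r^2x^n).$$
After multiplying $F$ and $x^n$ by constants, we have
$$\Gamma\to0,\qquad r^{-2}F\to x^n-(x^1)^2,\qquad y-x\to0\tag{2.2}$$
in $C^\infty$ on compact sets as $r\to0$. The last limit holds because $y-x$ is flat at $x=0$. The Gevrey bounds for $\hat\Gamma$ are uniform in $r$. We work in $\mathcal U=\{|x|<1,\ |v-e_1|<1/4\}$.

Let $q=(x,v,w)$, where $w$ is a second tangent vector, and set
$$\begin{aligned}X&=v\cdot\partial_x-\Gamma(v,v)\cdot\partial_v-\Gamma(v,w)\cdot\partial_w,\\ H&=w\cdot\partial_x-\Gamma(w,v)\cdot\partial_v-\Gamma(w,w)\cdot\partial_w,\qquad V=w\cdot\partial_v.\end{aligned}$$
Then
$$[V,X]=H,\qquad[V,H]=0,\qquad[X,H]=R.\tag{2.3}$$
The curvature field $R$ has the form $R_1\cdot\partial_v+R_2\cdot\partial_w$ with $|R_l|\le\eta|w|^l$, where $\eta\to0$ as $r\to0$. The fields $X,H,V,\partial_v,\partial_w$ preserve the measure $dq=c|\det g|^{3/2}dx\,dv\,dw$, whose density we normalize to be $1$ at $x=0$.

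For a function $Y(x,v)$, let $Y_j(q)=V^jY/j!$ be the coefficient of $\zeta^j$ in the Taylor series of $Y(x,v+\zeta w)$. Then
$$VY_{j-1}=jY_j,\qquad\partial_wY_j=\partial_vY_{j-1},\qquad XY_j+HY_{j-1}=(XY)_j.\tag{2.4}$$

Let $(\tilde x,\tilde v,\tilde w)$ be the point where the $X$-orbit of $q$ crosses $x^1=0$. Define
$$\beta(x,v)=\tilde x^n+|\tilde x''|^2+|\tilde v-e_1|^2.$$
Thus $X\beta=0$ and $X\tilde w=0$. In the limit $r=0$ we have $\tilde x=x-x^1v/v^1$, $\tilde v=v$, $\tilde w=w$, and
$$\beta\ge x^n-(x^1)^2+\tfrac13\big((x^1)^2+|v-e_1|^2\big)+|\tilde x''|^2 .$$

Fix a small $\lambda_0>0$. Put $\Sigma=\{x^n\ge(x^1)^2-\lambda_0\}$ and
$$\mathcal K_\lambda=\{(x,v)\in\mathcal U;\ x\in\Sigma,\ \beta\le\lambda\},\qquad 0<\lambda\le\lambda_0 .$$
For small $r$, we have $F<0$ outside $\Sigma$. Moreover $\beta\geq-2\lambda_0$ and $|x|+|v-e_1|\le C\sqrt{\lambda_0}$ on $\mathcal K_\lambda$, so this set is compact in $\mathcal U$. Computing at $r=0$, we also get
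$$H\big(\beta+|\tilde w-e_n|^2\big)\ge\tfrac12\quad\text{if }x\in\Sigma\text{ and }\beta+|\tilde w-e_n|^2\le\lambda_0,\tag{2.5}$$
provided $\lambda_0$, and then $r$, are small enough.

All integrands below vanish for $x\notin\Sigma$, so inequalities for weights are needed only over $\Sigma$. We fix $N=4n$. Constants $C$ may change from line to line, but do not depend on the parameters $j,\lambda,\varepsilon,\delta,A,K,L$ introduced below. In case (b) they are also independent of small $r$. In case (a) we fix one small $r$.

## 3 Analyticity in the velocity

Let $\varrho_0=(\lambda-\beta)_+$, and set
$$\varphi=4n\log\varrho_0+\tfrac12(x^1)^2-\tfrac12|\tilde w|^2,\qquad W_j=e^{(j-1/2)\varphi}.$$
Over $\mathcal K_\lambda$ we have
$$\varphi\le0,\qquad |X\varphi|\le\tfrac12,\qquad X^2\varphi-(X\varphi)^2\ge\tfrac12.\tag{3.1}$$
Norms in this section are those of $L^2(\mathcal U\times\mathbf R^n,dq)$.

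**Lemma 1** *Let $Y(x,v)$ be a smooth real vector function, and put $n_j=j\|W_jY_j\|+\|W_jXY_j\|$. If $j\ge2$, and $Y_{j-1}$ vanishes for $x\notin\Sigma$, then*
$$n_j\le C\big(n_{j-1}+j^{1/2}\|W_j(XY)_j\|\big).$$

*Proof:* Let $\tau=j-1/2$ and $\Box=\frac12(XV+VX)=XV+\frac12H$. By (2.4), $(\Box+\tau H)Y_{j-1}=j(XY)_j$. Therefore $z=W_jY_{j-1}$ solves $(S+\tau B)z=jW_j(XY)_j$, where
$$S=\Box+\tau^2(X\varphi\,V\varphi-H\varphi),\qquad B=H-(X\varphi)V-(V\varphi)X-\Box\varphi .$$
Since $S$ is symmetric and $B$ is skew,
$$\tau\|Bz\|^2+2(Sz,Bz)\le Cj\|W_j(XY)_j\|^2.\tag{3.2}$$

Derivatives of $\varphi$ of order $l\le3$ along $X,H,V$ are $O(\varrho_0^{-l}\langle w\rangle^C)$. Put
$$E=\varrho_0^{-2}\langle w\rangle^C(|Xz|+j|z|).$$
As $W_j=e^\varphi W_{j-1}$, we have $\|E\|\le Cn_{j-1}$. Integration by parts gives
$$2(\Box z,Bz)=-(Xz,[V,B]z)-(Vz,[X,B]z),$$
and by (2.3),
$$\begin{aligned}[V,B]&=-(VX\varphi)V-(V^2\varphi)X-(V\varphi)H-V\Box\varphi,\\ [X,B]&=R-(X^2\varphi)V+(X\varphi)H-(XV\varphi)X-X\Box\varphi .\end{aligned}$$
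Substitute $Hz=Bz+(X\varphi)Vz+O(E)$. The zero order part of $S$ contributes $O(\|E\|^2)$ to $(Sz,Bz)$. Hence $2(Sz,Bz)$ is at least
$$\int\Big[\big(X^2\varphi-(X\varphi)^2\big)|Vz|^2-|X\varphi||Vz||Bz|-|Vz||Rz|-CE\big(|Vz|+|Bz|+E\big)\Big]dq .$$
By (3.1) and (3.2), this bounds $\|Vz\|$ and $\|Bz\|$, and therefore $\|Hz\|$. Using (2.4) again,
$$n_j\le C\big(n_{j-1}+j^{1/2}\|W_j(XY)_j\|+\|Rz\|\big).$$

To estimate $Rz$, note that $Y_j$ is a homogeneous polynomial of degree $j$ in $\tilde w$, and that $W_j$ is radial in $\tilde w$. Expansion in spherical harmonics gives $\|W_j|w|\partial_wY_j\|\le Cj\|W_jY_j\|$. The same holds for $Y_{j-1}$, with any radial weight. Since $\partial_vY_{j-1}=\partial_wY_j$, we get $\|Rz\|\le C\eta n_j+Cn_{j-1}$. The first term is absorbed for small $r$. □

**Proposition 1** *Let $0<\varepsilon<\lambda$. The following bounds hold for $\beta\le\lambda-\varepsilon$, $|w|\le2$ and $|\alpha|\le N+1$.*

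*(a) In case (a) of Theorem 6, there is $A$ with $|\partial_q^\alpha u_j|\le(A/4)^{j+1}$ for all $j\ge m$.*

*(b) In case (b), there are $N_1$ and $C$ with the following property. If $\|\partial_vy\|_{C^{N_1}(\mathcal K_\lambda)}\le\delta$, $L\ge2$ and $L^C\delta\le1$, then*
$$|\partial_q^\alpha y_j|+|\partial_q^\alpha(Xy)_{j+1}|\le\delta(A/4)^{j+1},\qquad1\le j\le L,\quad A=C\varepsilon^{-4n}.\tag{3.3}$$

*Proof:* We start with (b). Let $Y$ consist of the derivatives $\partial^\alpha y$ and $\partial^\alpha Xy$ in $(x,v)$, with $|\alpha|\le2N+2$. By (2.1), each component of $XY$ is a finite sum of terms of two types. The first is a component of $Y$ times a polynomial of degree at most $2$ in $v$, with coefficients smooth in $x$. The second is
$$(\partial^\nu\hat\Gamma)(y)\,\partial^{\alpha_1}y\cdots\partial^{\alpha_p}y\;\partial^{\alpha'}Xy\;\partial^{\alpha''}Xy,$$
where the orders of the $\alpha$'s add up to at most $2N+2$.

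Call the Taylor coefficients $(\partial^\alpha y)_i$, $i\ge1$, and $(\partial^\alpha Xy)_i$, $i\ge2$, *small*. They vanish for $x\notin\Sigma$. For $j\ge4$, the coefficient $(XY)_j$ is a sum of monomials, each containing $\ell\ge1$ small factors. These monomials have the following properties.

- The indices of the small factors add up to $j-l$, with $l\in\{0,1,2\}$.
- At most one small factor has $|\alpha|>N+1$.
- By the Gevrey bounds, the remaining factor is at most $\langle w\rangle^l(C\ell^s)^\ell$.
- There are at most $(Cj)^\ell$ monomials for a given $\ell$, and at most $C$ for $\ell=1$.

In Lemma 1, the terms with $\ell=1$ contribute at most $Cj^{-1/2}(n_j+n_{j-1}+n_{j-2})$. Fix $j_0\ge2n+4$ so large that the $n_j$ term is absorbed for $j\ge j_0$. Then fix $N_1$ so that the small coefficients with $i\le j_0$ are $O(\delta|w|^i)$ over $\mathcal K_\lambda$.

We prove by induction that $n_j\le\delta A_0^j$ for $2\le j\le L+1$, with a large constant $A_0$. This is clear for $j\le j_0$. Assume it for all indices below $j$. Apply the embedding $H^{2n}(\mathbf R^{3n})\subset L^\infty$, converting $w$-derivatives by (2.4). The spare factor $e^{\varphi/2}$ compensates for the derivatives of the weight. For small coefficients $Y_i^\alpha$ with $i<j$ and $|\alpha|\le N+1$, we obtain
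$$|e^{i\varphi}Y_i^\alpha|\le Ci^{2n}\delta A_0^i .\tag{3.4}$$

In a monomial with $\ell\ge2$, write $W_j=W_{i_1}e^{i_2\varphi}\cdots e^{i_\ell\varphi}e^{l\varphi}$, where $i_1$ is the index of a small factor with the largest $|\alpha|$. Estimate that factor in $L^2$ and the others by (3.4). This gives
$$n_j\le C(n_{j-1}+n_{j-2})+A_0^j\sum_{\ell\ge2}(L^{C'}\delta)^\ell .$$
The induction closes if $A_0$ and the exponent in the hypothesis $L^C\delta\le1$ are large enough. Now (3.3) follows from (3.4) and (2.4).

In case (a), take $Y=(\partial^\alpha u)_{|\alpha|\le2N+2}$. For $j>m+2$ only the terms with $\ell=1$ occur. Hence $n_j\le C(n_{j-1}+n_{j-2})$ for all large $j$, and we conclude in the same way. □

## 4 Estimates for the Borel transform

Let $A\ge\varepsilon^{-1}$, and let $T$ be $2A$ times the backward shift on $\ell^2$, that is, $(TU)_l=2AU_{l+1}$ for $l\ge0$. We use the same notation on finite sums of copies of $\ell^2$. Put
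$$\varrho=\big(\lambda-\varepsilon-\beta-|\tilde w-e_n|^2\big)_+ .$$
Over $\Sigma$, where $\varrho>0$, we have $\varrho\le1$, $X\varrho=0$, and $H\varrho\le-1/2$ by (2.5).

For parameters $K\ge1$ and $\kappa$, and $k\in\mathbf R$, define
$$h=K\varrho^\kappa,\qquad\sigma=|k|/h,\qquad G(\sigma)=e^{-2\sigma-\sigma^2},\qquad\|U\|_K^2=\iint\varrho^\kappa G(\sigma)|U|^2\,dq\,dk .$$

We consider functions $U(q,k)=e^{ikT}U(q,0)$, where $U(\cdot,0)$ is real, of class $C^2$, and zero for $x\notin\Sigma$. Write $\mathcal L=TX+H$. We assume that for $\varrho>0$,
$$|U|+|\nabla_qU|\le\delta'\ \text{ at }k=0,\qquad|\mathcal LU|\le C_1A^2|U|+E_1,\qquad|(T\partial_w-\partial_v)U|\le E_2 .\tag{4.1}$$
We take $\kappa=C_2A^2$, with $C_2$ large depending on $C_1$. The letter $\Lambda$ denotes quantities of the form $\exp(CA^3)$.

**Lemma 2** *Under these assumptions, uniformly in $K\geq1$,*
$$\|U\|_K\le\Lambda\delta'+C\|E_1\|_K+C\|(1+\sigma)E_2\|_K .$$

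*Proof:* The strip $|k|\le1$ contributes $\Lambda\delta'$, and $U(q,-k)=\overline{U(q,k)}$. It therefore suffices to consider $k\ge1$, and all double integrals in this proof are over that range. The weights there are smooth and flat at $\varrho=0$.

Let $D=-iX$ and $\mathcal J=\operatorname{Re}\langle U,DU\rangle$. Then $\mathcal LU=(H+D\partial_k)U$, and $|\partial_kU|\le2A|U|$. For real weights $\Theta_1,\Theta_2$ with $X\Theta_2=0$, integration by parts in $q$ gives
$$2\operatorname{Re}\int\Theta_1\langle U,\mathcal LU\rangle=\int\big(\Theta_1\partial_k\mathcal J-(H\Theta_1)|U|^2\big)+O\Big(A\int|X\Theta_1||U|^2\Big),\tag{4.2}$$
$$2\operatorname{Re}\int\Theta_2\langle DU,\mathcal LU\rangle=\int\big(\Theta_2\partial_k|DU|^2-(H\Theta_2)\mathcal J\big)+O\Big(\int|\Theta_2||U||RU|\Big).\tag{4.3}$$

Take $\Theta=hG(\sigma)$, $\Theta_1=H\Theta$ and $\Theta_2=\partial_k\Theta=G'$. Add the two identities and integrate by parts in $k$. The boundary terms at $k=1$, here and below, are bounded by $b=K\Lambda\delta'^2$. Up to sign, the main term is the integral of
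$$(H^2\Theta)|U|^2+2(H\partial_k\Theta)\mathcal J+(\partial_k^2\Theta)|DU|^2=\frac{G''}{h}\,|DU-\sigma(Hh)U|^2+(G-\sigma G')(H^2h)|U|^2 .$$
Both $G''$ and $G-\sigma G'$ are at least $(1+\sigma)^2G$. For large $\kappa$ we also have $H^2h\ge\kappa^2\varrho^{-2}h/8$. So the main term is at least $I_1+I_2/8$, where
$$I_1=\iint\frac{G''}h|DU-\sigma(Hh)U|^2,\qquad I_2=\kappa^2\iint\varrho^{-2}(1+\sigma)^2\Theta|U|^2 .$$

The multiplier of $\mathcal LU$ is $G'(DU-\sigma(Hh)U)+G(Hh)U$. The left-hand sides therefore contribute at most
$$C(I_1+I_2)^{1/2}\Big(\iint\Theta|\mathcal LU|^2\Big)^{1/2}.$$
Since $X\Theta_1=R\Theta=(G-\sigma G')Rh$, the error in (4.2) contributes at most $CA\kappa^{-1}I_2$.

For the error in (4.3), put
$$I_3=\iint h^{-1}G|\partial_wU|^2,\qquad I_4=\iint(1+\sigma)^2\Theta E_2^2 .$$
By (4.1), $|\partial_vU|\le2A|\partial_wU|+E_2$. Also $h^{-1}\le\sigma$ for $k\geq1$. That error is thus at most
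$$C\kappa^{-1}I_2^{1/2}\big(AI_3^{1/2}+I_4^{1/2}\big).\tag{4.4}$$

It remains to bound $I_3$. Let $G_1(\sigma)=\int_\sigma^\infty G$. Then $G_1\le G$, $\partial_kG_1=-G/h$ and $|\nabla_qG_1|\le C\kappa\varrho^{-1}\sigma G$. By (4.1), $\partial_k\partial_wU=i\partial_vU+O(E_2)$. Integrating by parts in $k$,
$$I_3\le2\operatorname{Re}\iint G_1\langle\partial_wU,i\partial_vU\rangle+C(I_3I_4)^{1/2}+b .$$
The first integrand is antisymmetric in $\partial_w$ and $\partial_v$. Two integrations by parts bound its integral by
$$C\iint|\nabla_qG_1||U|\big(|\partial_wU|+|\partial_vU|\big)\le CI_2^{1/2}\big(AI_3^{1/2}+I_4^{1/2}\big).$$
Hence $I_3\le C(A^2I_2+I_4+b)$. Insert this in (4.4). For large $C_2$ we obtain
$$I_2\le C\iint\Theta|\mathcal LU|^2+CI_4+Cb .$$
The term $C_1A^2|U|$ from (4.1) is absorbed by $I_2$. Division by $K$ finishes the proof. □

**Lemma 3** *Suppose that $U$ satisfies the second inequality in (4.1), and that $K\varepsilon^\kappa\ge2$. Then*
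$$\int_{\varrho\ge2\varepsilon}|U(q,0)|^2dq\le\Lambda\big(K^{-1}\|U\|_K\|XU\|_K+\|E_1\|_K^2\big).$$

*Proof:* Choose $\chi\in C_0^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Put $k_0=K\varepsilon^\kappa$ and $\Theta_1=(\varrho-\varepsilon)_+^\kappa\chi(k/k_0)$. Then $X\Theta_1=0$, $-H\Theta_1\ge\kappa\Theta_1/2$, and $\sigma\le1$ on the support of $\Theta_1$.

Integrate (4.2) over $k\in\mathbf R$, and absorb the term $C_1A^2|U|$. This gives
$$\iint\Theta_1|U|^2\le Ck_0^{-1}\|U\|_K\|XU\|_K+C\|E_1\|_K^2 .$$
For $\varrho\ge2\varepsilon$ and $|k|\le1$ we have $\Theta_1\ge\varepsilon^\kappa$ and $|U(q,0)|\le e^{2A}|U(q,k)|$. Finally, $\varepsilon^{-\kappa}\le\Lambda$. □

## 5 Local uniqueness; proof of Theorem 6

### 5.1 The linear problem

Take $\lambda=\lambda_0$, $\varepsilon=\lambda_0/10$, and $A\geq\varepsilon^{-1}$ as in Proposition 1(a). Define
$$U^0(q,k)=e^{ikT}\big((2A)^{-l}u_{m+l}\big)_{l\ge0} .$$
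Since $(Xu)_j=0$ for $j>m$, (2.4) gives $\mathcal LU^0=0$ and $(T\partial_w-\partial_v)U^0=0$. So $U=(U^0,\nabla_qU^0)$ satisfies (4.1) with $E_1=E_2=0$.

By Lemma 2, $\|U\|_K$ is bounded as $K\to\infty$. Lemma 3, applied to $U^0$, then gives $u_m=0$ for $\varrho\ge2\varepsilon$. This set is a neighborhood of $(0,e_1,e_n)$, and $u_m$ is a polynomial in $w$. Part (a) follows.

### 5.2 The non-linear problem

Here only finitely many Taylor coefficients are controlled, so we cannot let $K\to\infty$. We obtain a superlinear gain instead, and iterate it.

**Proposition 2** *There are $\theta\in(0,1)$ and $C$ such that, for $0<4\varepsilon<\lambda\le\lambda_0$,*
$$\|\partial_vy\|_{C^{N_1}(\mathcal K_\lambda)}\le\delta\le\exp(-C\varepsilon^{-12n})\quad\text{implies}\quad\|\partial_vy\|_{L^2(\mathcal K_{\lambda-4\varepsilon})}\le\delta^{1+\theta}.$$

*Proof:* Let $L$ be the integer part of $\delta^{-\theta_0}$. We choose $\theta_0>0$ so small that each of the finitely many fixed powers $L^C$ below is at most $\delta^{-1/8}$. Take $A$ as in (3.3). By the hypothesis on $\delta$, we may assume that $L$ is large and that $\Lambda\le L^{1/100}$. We consider $1\le K\le L^{1/4}$.

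**The truncated equations.** For a complex variable $P$, set
$$a=\sum_{j=1}^Ly_jP^{-j},\qquad b=\sum_{j=1}^L(Xy)_{j+1}P^{-j},\qquad c=P(Xy)_0+(Xy)_1 .$$
By (3.3), $a$, $b$ and their $q$-derivatives of order at most $N+1$ are bounded by $A\delta$ for $|P|\ge A/2$.

Let $\hat\Gamma_L(z)$ be the Taylor polynomial of degree $L$ of $\hat\Gamma(y(x,v)+z)$. We claim that, modulo polynomials in $P$,
$$\begin{gathered}(PX+H)a=b,\qquad(PX+H)b=-\hat\Gamma_L(a)(c+b,c+b),\\ (P\partial_w-\partial_v)a=(P\partial_w-\partial_v)b=0,\end{gathered}\tag{5.1}$$
up to errors which are $O(A^22^{-L})$ on $|P|=A$, together with $N$ derivatives in $q$.

For the linear equations this follows from (2.4) and (3.3). For the remaining one, consider
$$P^{-2}\big[(PX+H)(c+b)+\hat\Gamma_L(a)(c+b,c+b)\big].$$
This is a polynomial in $\zeta=1/P$, and by (2.1) it is divisible by $\zeta^{L+1}$. The coefficients of degree $\ell$ of $\hat\Gamma_L$ have $C^N$ norms at most $C(CL^s)^\ell$. So the expression is bounded for $|\zeta|\le2/A$, with $N$ derivatives in $q$. The Schwarz lemma proves the claim.

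**The Borel transform.** For a Laurent polynomial $f=\sum f_jP^{-j}$, put
$$|f|_A=\max_{|P|=A}|f|,\qquad \mathcal Bf(k)=e^{ikT}\big((2A)^{-l}f_{l+1}\big)_{l\ge0} .$$
The map $\mathcal B$ annihilates polynomials in $P$. It satisfies $\mathcal B(Pf)=T\mathcal Bf$ and $|\mathcal Bf|\le2Ae^{2A|k|}|f|_A$.

Suppose that $f$ and $f'$ contain only negative powers of $P$. The zeroth entry of $\mathcal B(P^{-j})$ is $(ik)^{j-1}/(j-1)!$. Splitting $P^lf$ into its polynomial and negative parts, we get
$$\mathcal B_l(ff')(k)=i\int_0^k\mathcal B_lf(k')\,\mathcal B_0f'(k-k')\,dk'+\sum_{j=1}^l(2A)^{-j}f_j\,\mathcal B_{l-j}f'(k).$$
For fixed $q$, the weight $\omega=G(\sigma)^{1/2}$ satisfies $\omega(k)\le\omega(k')\omega(k-k')$ when $k'$ lies between $0$ and $k$. Young's inequality yields
$$\|\omega\mathcal B(ff')\|_{L^2(dk)}\le[f]\,\|\omega\mathcal Bf'\|_{L^2(dk)},\qquad[f]:=|f|_A+\|\omega\mathcal Bf\|_{L^1(dk)}.\tag{5.2}$$

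Let $U=\mathcal B(\partial_q^\alpha a,\partial_q^\alpha b)_{|\alpha|\le N}$. By (5.1), $U$ satisfies (4.1) with
$$\delta'=CA^2\delta,\qquad E_2=CA^32^{-L}e^{2A|k|},\qquad E_1=E_2+|\mathcal N| .$$
Here $\mathcal N$ consists of the Borel transforms of the $q$-derivatives, of order at most $N$, of those terms in (5.1) which have degree at least $2$ in $(a,b)$. The components $U^0$ with $\alpha=0$ satisfy the same inequalities by themselves.

Since $h\le K$, we have $(1+\sigma)^2G\le Ce^{-k^2/K^2}$. As $A^2K^2\le L^{3/4}$, it follows that $\|(1+\sigma)E_2\|_K\le\delta^2$.

**The non-linear terms.** We claim that for $|\alpha|\le2n$ and every $q$ with $\varrho(q)>0$,
$$[\partial^\alpha a]+[\partial^\alpha b]\le L^C(\|U\|_K+\delta).\tag{5.12}$$
The range $|k|\le1$ contributes at most $\Lambda\delta$. So does the range $|k|\ge8Ah^2$, where $\omega\le e^{-4A|k|}$.

In the remaining range we have $h\ge(8A)^{-1/2}$. Hence $\varrho\ge\varrho^\kappa\ge1/L$, while $|k|\le L$ and $\sigma\le L$. It follows that $\varrho^\kappa$ and $\omega$ vary by a bounded factor on the ball of radius $L^{-6}$ about $q$. Sobolev's inequality on that ball, followed by the Cauchy–Schwarz inequality in $k$, proves the claim.

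In each monomial of $\mathcal N$, all factors except at most one carry at most $2n$ derivatives. The coefficients are polynomials of degree at most $2$ in $P$. By (5.2) and the claim,
$$\|\mathcal N\|_K\le\|U\|_K\sum_{\ell\ge2}L^{C\ell}(\|U\|_K+\delta)^{\ell-1}.$$
If $\|U\|_K\le\delta^{1/2}$, this term can be absorbed in Lemma 2, which then gives $\|U\|_K\le\Lambda\delta$. For $K=1$ the latter bound holds directly, because $\omega\le e^{-k^2/2}$. By continuity in $K$, it holds up to $K=L^{1/4}$. For that $K$ we also get $\|E_1\|_K\le\delta^{3/2}$.

Apply Lemma 3 to $U^0$. The first entry of $U^0(q,0)$ is $w\cdot\partial_vy$. If $\beta\le\lambda-4\varepsilon$ and $|\tilde w-e_n|^2\le\varepsilon$, then $\varrho\ge2\varepsilon$. Therefore
$$\|\partial_vy\|_{L^2(\mathcal K_{\lambda-4\varepsilon})}\le\Lambda\big(L^{-1/8}\delta+\delta^{3/2}\big)\le\delta^{1+\theta_0/10}.\qquad\square$$

*Proof of Theorem 6(b):* Let $\mu(\lambda)=\|\partial_vy\|_{L^2(\mathcal K_\lambda)}$. Fix a large $N_2$. By (2.2), $\|\partial_vy\|_{C^{N_2}(\mathcal U)}\le1$ for small $r$. Since $\partial_vy=0$ for $x\notin\Sigma$, interpolation on balls of radius $\varepsilon/C$ gives
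$$\|\partial_vy\|_{C^{N_1}(\mathcal K_{\lambda-\varepsilon})}\le C\varepsilon^{-C}\mu(\lambda)^{1-\theta/4}.$$
Combining this with Proposition 2, we get
$$\mu(\lambda-5\varepsilon)\le\mu(\lambda)^{1+\theta/4}\quad\text{whenever}\quad\mu(\lambda)\le\exp(-C\varepsilon^{-12n}).$$

Start from $\lambda_0$ and use $\varepsilon_j=\lambda_0/(20j^2)$, $j\geq1$. Then $\sum5\varepsilon_j<\lambda_0/2$. The quantity $\log(1/\mu)$ grows geometrically along the iteration, while $\varepsilon_j^{-12n}$ grows polynomially. So all steps are allowed if $\mu(\lambda_0)$ is small enough, which by (2.2) is the case for small $r$.

We conclude that $\mu(\lambda_0/2)=0$. Since $\mathcal K_{\lambda_0/2}$ is a neighborhood of $(0,e_1)$, the proof is complete. □

## 6 Continuation in the space of geodesics; proofs of Theorems 1, 3, 4 and 5

Let $g$ have any signature. Let $\mathcal G$ be a connected hypersurface in the unit tangent bundle, transversal to $X$. We regard its points as geodesics $\gamma:[0,\ell(\gamma)]\to M$, with $\ell$ smooth, and assume that $(\gamma,t)\mapsto\dot\gamma(t)$ is an embedding.

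On the image of this embedding, let $u$, or $\Phi$ and $y$, be as in Theorem 6, with no hypothesis involving $F$. Let $\mathcal S$ be the support of $\partial_v^mu$, respectively of $\partial_vy$. Assume that $\mathcal S$ does not meet the ends $t=0$ and $t=\ell(\gamma)$.

**Proposition 3** *Suppose that $\mathcal S\ne\emptyset$, and that some geodesic in $\mathcal G$ misses $\mathcal S$. Then there are $(x_1,v_1)\in\mathcal S$ and $0\ne\xi\perp v_1$ such that, for all unit $v\perp\xi$ near $v_1$, the field $J_{v,\xi}$ has a second zero at a point of $\mathcal S$.*

*Proof:* We write the proof for $y$ and use two facts. First, if $y=\psi(x)$ on an open set, then $\psi$ is a local isometry. Second, for a local isometry $\psi$, the equality $y=\psi(x)$ on an open set propagates along orbits as long as $\psi$ is defined, because both sides trace geodesics. For $u$, replace $\psi(x)$ by a polynomial $p(x,v)$ of degree at most $m-1$ with $Xp=Xu$. The same two facts hold.

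Let $\mathcal C\subset\mathcal G$ be the closed set of geodesics meeting $\mathcal S$. Say that $\gamma\in\mathcal C$ is *exposed* by a smooth function $\beta$ on $\mathcal G$ if $\beta(\gamma)=0$, $d\beta(\gamma)\ne0$, and $\beta\ge0$ on $\mathcal C$ near $\gamma$. Exposed geodesics exist, since $\mathcal C$ is a proper non-empty closed subset of a connected manifold.

The tangent space $T_\gamma\mathcal G$ consists of the normal Jacobi fields $Y$. There is a unique such field $J\ne0$ with
$$d\beta(Y)=g(J',Y)-g(J,Y').$$
We view $\beta$ as a function of $(x,v)$, constant on orbits. Its differential along the fiber vanishes at $\dot\gamma(t)$ exactly when $J(t)=0$. Let $t_1\le t_2$ be the first and the last time at which $\dot\gamma\in\mathcal S$.

**Step 1: $J(t_1)=J(t_2)=0$.** Suppose $J(t)\ne0$. Near $\dot\gamma(t)$, the function $\beta$ is a coordinate on the fibers, so $y=\psi(x)$ on $\{\beta\le0\}$ for a local isometry $\psi$. For $t'$ near $t$, we have $\dot\gamma(t')\notin\mathcal S$ if and only if $y=\psi(x)$ near $\dot\gamma(t')$. This condition does not depend on $t'$. Hence $t$ is neither $t_1$ nor $t_2$.

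**Step 2: $t_1<t_2$.** Put $(x_1,v_1)=\dot\gamma(t_1)$ and $\xi=J'(t_1)\ne0$. Add to $\beta$ a large multiple of the squared distance from $\gamma$. Then $\beta$ is strictly convex on the fibers near $(x_1,v_1)$. Let $F(x)$ be the local minimum of $\beta(x,\cdot)$.

The function $F$ is smooth, with $F(x_1)=0$ and $\nabla F(x_1)=\xi$. Along $\gamma$ we have $\beta=0$, while the fiber gradient of $\beta$ has size comparable to $|t-t_1|$. Thus $F(\gamma(t))\le-(t-t_1)^2/C$, and (1.1) holds at $(x_1,v_1)$. For $F(x)<0$, the value of $y$ is constant on the convex set $\{\beta(x,\cdot)\le0\}$. This defines a local isometry $\psi$ on $\{F<0\}$.

Fix a small $t_*>0$. For $\gamma'$ near $\gamma$, the function $F\circ\gamma'$ is strictly concave on $[t_1-t_*,t_1+t_*]$, with an interior maximum. Also, $y=\psi(x)$ near $\dot\gamma'(t_1-t_*)$, since $\dot\gamma(t_1-t_*)\notin\mathcal S$. Consequently,
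$$y=\psi(x)\text{ near }\dot\gamma'(t)\quad\text{if }F<0\text{ on }\gamma'([t_1-t_*,t]).\tag{6.1}$$

If $t_1=t_2$, the same holds with $[t,t_1+t_*]$ in place of $[t_1-t_*,t]$. By concavity, one of the two statements applies at each $(x,v)$ near $(x_1,v_1)$ with $F(x)<0$. Theorem 6 then gives $(x_1,v_1)\notin\mathcal S$, a contradiction.

**Step 3: a minimal exposed geodesic.** Choose $\gamma$ and $\beta$ so that the number $\nu$ of zeros of $J$ in $[t_1,t_2]$ is minimal. Take $t_*$ so small that $t_1$ and $t_2$ are the only zeros within distance $t_*$ of $\{t_1,t_2\}$. Put
$$\beta_1(\gamma')=\max_{|t-t_1|\le t_*}F(\gamma'(t)).$$
This function is smooth, and $\beta_1\le\beta$ with equality at $\gamma$. So $d\beta_1(\gamma)=d\beta(\gamma)$. We claim that $\beta_1\ge0$ on $\mathcal C$ near $\gamma$.

Suppose not. Take coordinates $z$ centered at $\gamma$ with $z_1=\beta_1$. Near $0$ we have $z_1\ge-c|z|^2$ on $\mathcal C$ for some $c>0$, and there are $z^j\in\mathcal C$ with $z^j\to0$ and $z^j_1<0$. Minimize $z_1+4c|z-z^j|^2$ over the part of $\mathcal C$ in a small closed ball. A minimizer satisfies $z_1<0$ and $|z|\le2|z^j|$. It is thus an exposed geodesic $\gamma^j$ with $\beta_1(\gamma^j)<0$. Moreover $\gamma^j\to\gamma$, and the associated Jacobi fields $J^j$ converge to $J$.

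By (6.1), $\gamma^j$ meets $\mathcal S$ only at times in $[t_1+t_*,t_2+t_*]$. Zeros of non-trivial Jacobi fields are simple, so $J^j$ has at most $\nu-1$ zeros there for large $j$. This contradicts minimality and proves the claim.

**Step 4: rotating the geodesic.** Let $v\perp\xi$ be a unit vector at $x_1$ close to $v_1$. We show that $(x_1,v)\in\mathcal S$.

Otherwise $y=\psi'(x)$ near $(x_1,v)$, with $\psi'$ a local isometry on a full neighborhood of $x_1$. At each nearby $x$ with $F(x)<0$, statement (6.1) applies to the open set of vectors $v'$ near $v$ with $dF(v')>0$. Hence $\psi'=\psi$ on $\{F<0\}$ near $x_1$. Then $y=\psi'(x)$ propagates along $\gamma$ past $t_1$, contrary to $(x_1,v_1)\in\mathcal S$.

So the geodesic through $(x_1,v)$ lies in $\mathcal C$. Along it, $F$ has its local maximum $0$ at $x_1$. By Step 3 it is exposed by $\beta_1$. The differential of $\beta_1$ there is $Y\mapsto g(\xi,Y(x_1))$, so the associated Jacobi field is $J_{v,\xi}$. By Steps 1 and 2, this field vanishes at two different times at which the geodesic meets $\mathcal S$. □

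*Proof of Theorem 1:* Let $I_gf=0$. We first argue as in [SU1, Lemma 4], where $m=2$. Solving a triangular system of ODEs along the normal geodesics gives a tensor $p$, vanishing on $\partial M$, such that $f-dp$ has no normal components near $\partial M$. If its leading Taylor coefficient in the normal variable were non-zero on some tangent vector, the integrals over nearby short geodesics would be non-zero. We may thus assume that $f$ is flat at $\partial M$.

Extend $g$ to a non-trapping metric on a slightly larger manifold $M_1$, in which geodesics leaving $M$ do not return. Extend $f$ by zero. Let $u(x,v)$ be the integral of $f$ over the past half of the geodesic through $(x,v)$. Then $u$ is smooth and homogeneous of degree $m-1$, $Xu=f$, and $u=0$ outside $M$.

Let $\mathcal G$ be the set of strictly inward unit vectors at $\partial M_1$. It is connected, being a quotient of the unit tangent bundle of the interior. Short geodesics miss $\mathcal S$, and $\mathcal S$ lies over $M$. Since there is no rigid focusing, Proposition 3 gives $\mathcal S=\emptyset$. So $u(x,\cdot)$ is a polynomial. It defines a smooth tensor $p$ with $f=dp$ and $p=0$ on $\partial M$. □

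*Proof of Theorem 3:* Equality of the lens data gives $\rho_g=\rho_{\hat g}$ near the diagonal of $\partial M\times\partial M$. We use [SUV2, Theorem 1.1(i)]. It states that for $n\geq3$, two smooth metrics whose boundary distance functions agree near a strictly convex boundary point are isometric near that point, by an isometry fixing the boundary. These local isometries identify the boundary normal coordinates, so they fit together. We may therefore assume that $g=\hat g$ near $\partial M$.

Let $\mathcal G$ be the set of strictly inward unit vectors at $\partial M$. Define $\Phi(\dot\gamma(t))=\dot{\hat\gamma}(t)$, where $\hat\gamma$ is the $\hat g$-geodesic with the same initial vector as $\gamma$. Because the lens data agree, $\Phi=\mathrm{Id}$ near both ends of each geodesic, and along all short geodesics.

Proposition 3 gives $\partial_vy=0$. Hence $y=\psi(x)$, where $\psi:M\to M$ is a local isometry which preserves the interior and is the identity near $\partial M$. It is a covering map with one sheet, and thus a diffeomorphism. □

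*Proof of Theorem 4:* Let $\mathcal G$ be the connected set of future unit timelike vectors over $S_-$, with each geodesic ending on $S_+$.

In case (b), each time separation function is smooth where it is positive, and equals the length of the connecting geodesic. Its tangential gradients determine the initial and final vectors. The timelike lens data therefore agree, and we define $\Phi$ as above. In case (a) we define $u$ as above.

The causal past of a compact set meets $S_-$ in a compact set. Since $S_-$ is not compact, some geodesic in $\mathcal G$ misses $\mathcal S$. There are no conjugate points, so $\mathcal S=\emptyset$ by Proposition 3.

The future unit hyperboloid at each point is connected. Thus $u=p(x,v)$, which proves (a), or $\Phi=d\psi$. In the second case, $\Phi$ is a bijection of the future unit bundles which maps fibers onto fibers. Hence $\psi$ is a diffeomorphism. □

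*Proof of Theorem 5:* We may take $O$ connected. Let $\mathcal G$ be the set of strictly inward unit vectors over $O$. As in the previous proof, we define $u$ or $\Phi$ and obtain $\mathcal S=\emptyset$, starting this time from a short geodesic.

At each interior point, the directions of the geodesics arriving from $O$ form a non-empty connected open set. So $u=p(x,v)$, or $y=\psi(x)$, throughout the interior. In a thin collar of $\partial M$, one half of every geodesic reaches $\partial M$ without leaving the collar, by strict convexity. Hence $p=0$, or $\psi=\mathrm{Id}$, in the collar. We conclude as in the proof of Theorem 3. □

## 7 Generic non-trapping metrics; proof of Theorem 2

Let $\mathcal F$ be the set of non-trapping metrics for which there are $x\in M$, orthonormal vectors $v,v',\xi$ at $x$, and a smooth function $t(s)$ such that
$$J_{v(s),\xi}(t(s))=O(s^7),\qquad v(s)=v\cos s+v'\sin s .\tag{7.1}$$
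We require that $t(0)>0$, and that the geodesic through $(x,v)$ stay in $M$ up to time $t(0)$. Metrics are extended smoothly past $\partial M$. The condition does not depend on the extension.

A zero of a non-trivial Jacobi field is a non-degenerate minimum of its squared norm. In (7.1) we may therefore take $t(s)$ to be the nearby minimum point, which depends smoothly on the data. The number $t(0)$ is bounded above and below, locally uniformly in $g$. It follows that $\mathcal F$ is closed. For a fixed metric, the solutions of (7.1), described by $(x,v,v',\xi)$ and the $6$-jet of $t$, form a compact set, and solutions for nearby metrics lie near this set.

Rigid focusing implies (7.1). Indeed, by Baire's theorem the second zero lies in one short time interval for an open set of vectors $v\perp\xi$. It then depends smoothly on $v$. It remains to show that $\mathcal F$ has empty interior.

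Fix $g$ and a solution of (7.1), with geodesic $\gamma$. Near $\gamma(t(0))$ choose coordinates $(\tau,z)\in\mathbf R\times\mathbf R^{n-1}$ with $d\tau(\dot\gamma)\ne0$. Write the geodesic issued from $x$ in a nearby direction $\vartheta$ as $z=Z(\vartheta,\tau)$. Then (7.1) says that the $6$-jet of $\partial_\xi Z(v(s),\tau(s))$ vanishes at $s=0$. We claim that conformal variations of $g$ produce an arbitrary first variation of this jet.

Use polar coordinates $(t,\vartheta)$ at $x$, and consider $(1+2\epsilon a)g$ with
$$a=\chi_1(t)\phi_1(\vartheta)+\chi_2(t)\phi_2(\vartheta).$$
Here $\chi_i\geq0$ has integral $1$ and is concentrated near a small time $t_i$, with $t_1\ne t_2$. We choose these times so that $\gamma$ passes through $\gamma(t_i)$ only once. The functions $\phi_i$ are supported near $v$.

In a parallel normal frame, let $S(t)$ and $C(t)$ be the Jacobi matrices with initial data $(0,I)$ and $(I,0)$. The normal variation of a geodesic solves the Jacobi equation with source $\sum\chi_i(S^{T})^{-1}\nabla\phi_i$. Beyond the support of $a$, it equals
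$$S(t)\sum_i\Psi_i\nabla\phi_i-C(t)\sum_i\nabla\phi_i,\qquad\Psi_i=\int\chi_i\,C^T(S^T)^{-1}dt .$$
The matrix $\Psi_i$ is close to $I/t_i$, so we can make $\Psi_1-\Psi_2$ invertible. The pair $(S(t),C(t))$ is onto. Consequently the first variation of $Z$ has the form
$$Q_1(\vartheta,\tau)\,d\phi_1+Q_2(\vartheta,\tau)\,d\phi_2,$$
where $(Q_1,Q_2)$ is onto.

Choose coordinates $\vartheta_1,\dots,\vartheta_{n-1}$ on the sphere in which $v(s)=(s,0,\dots,0)$ and $\xi=\partial/\partial\vartheta_2$ along this curve. Take $\phi_i=\vartheta_1^j\vartheta_2\,l_i(\vartheta)$ near $v$, with $l_i$ linear. Along the curve, $d\phi_i=O(s^{j+1})$, while $d(\partial_2\phi_i)$ is $s^j$ times a covector which can be prescribed by the choice of $l_i$. The variation of $\partial_\xi Z$ is then $s^je+O(s^{j+1})$, with $e\in\mathbf R^{n-1}$ arbitrary. Taking $j=0,\dots,6$ proves the claim.

By compactness, a single finite-dimensional family of conformal perturbations of $g$ makes the $7(n-1)$ equations (7.1) independent near all their solutions. The unknowns $(x,v,v',\xi)$ and the jet of $t$ have total dimension $(4n-6)+7$. For $n\ge3$ this is less than $7(n-1)$. The perturbation parameters near $0$ for which a solution exists therefore form a set of measure zero. Hence $g$ is not an interior point of $\mathcal F$, and Theorem 2 is proved. □
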